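\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\supp}{supp}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\eps}{\varepsilon}
\allowdisplaybreaks

\title{The Number of Sets with Distinct Subset Sums}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $f(n)$ denote the number of subsets of $\{1,\ldots,n\}$ all of whose subset sums are distinct. The problem of estimating $f(n)$ was raised in 1990 by Cameron and Erd\H{o}s, whose bounds place it between $n^{(1+o(1))\log_3 n}$ and $n^{(1+o(1))\log_2 n}$. We determine the correct exponent by proving that
$$
f(n)=n^{(1+o(1))\log_3 n}\;.
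$$
We deduce the same estimate for the number of knapsack partitions of $n$. Along the way we prove an approximate duality theorem for cyclic groups.
\end{abstract}

\section{Introduction}

A sequence $a_1,\ldots,a_k$ in an abelian group is \emph{dissociated} if its $2^k$ subset sums are distinct, that is, if $\sum\xi_ja_j\neq0$ for every nonzero $\xi\in\{-1,0,1\}^k$. The largest size of a dissociated subset of $[n]=\{1,\ldots,n\}$ is easily seen to be\footnote{Logarithms are to base $2$ unless another base is shown.} $(1+o(1))\log n$. The lower order term is the subject of a famous problem of Erd\H{o}s, see \cite{AB,Chak,DFX} for its present state. Our goal here is to count the dissociated subsets of $[n]$. We denote their number by $f(n)$.

The systematic study of such counting problems began with a paper of Cameron and Erd\H{o}s \cite{CE}, which considers three additive conditions. The first is being sum-free, and here the problem was solved by Green \cite{Green} and Sapozhenko \cite{Sap}. The second is being a Sidon set, for which see \cite{KLRS,ST}. The third is being dissociated, for which they obtained the following.

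\begin{theorem}[Cameron--Erd\H{o}s \cite{CE}]\label{thmCE}
We have $n^{(1+o(1))\log_3 n}\leq f(n)\leq n^{(1+o(1))\log_2 n}$.
\end{theorem}

The upper bound counts all sets of the permitted size. For the lower bound, note that a dissociated set of size $j$ forbids at most $3^j$ further elements. We can therefore make $\lfloor\log_3n\rfloor$ successive choices, each in at least $n/2$ ways. To the best of our knowledge neither exponent has been improved. There are certainly many dissociated sets of size far above $\log_3n$. For example, by taking integers divisible by distinct exact powers of $2$, Dutta \cite{Dutta} exhibits $n^{(1/2+o(1))\log n}$ of size $(1+o(1))\log n$. Our main result is that the greedy bound is nevertheless the truth.

\begin{theorem}\label{thmmain}
We have
$$
f(n)=n^{(1+o(1))\log_3 n}\;.
$$
Furthermore, when $n$ is prime the same estimate holds for the number of dissociated subsets of $\Z_n$.
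\end{theorem}

The group matters here, as $\Z_2^d$ has order $n=2^d$ and $n^{(1+o(1))\log_2n}$ dissociated subsets.

Our second result concerns restricted partitions. Ehrenborg and Readdy \cite{ER} call a partition a \emph{knapsack partition} if different sub-multisets of its parts have different sums.

\begin{theorem}\label{thmknap}
The number of knapsack partitions of $n$ is $n^{(1+o(1))\log_3 n}$.
\end{theorem}

One ingredient of the proof may be useful elsewhere. For a measure $\nu$ on $\Z_N$ write $\hat\nu(\theta)=\sum_x\nu(x)e(\theta x)$, where $e(x)=e^{2\pi ix/N}$, and put $\Spec_\tau(\nu)=\{\theta:|\hat\nu(\theta)|\geq\tau\}$. Let $\nu_T$ denote $\nu$ conditioned on $T$.

\begin{theorem}\label{thmdual}
For all $0<\tau,\eta,\delta<1$ the following holds for large $N$. For every probability measure $\nu$ on $\Z_N$ there is a set $T$ with $\nu(T)\geq N^{-\delta}$ and
$$
|\Spec_{1-\eta}(\nu_T)|\geq N^{-\delta}|\Spec_\tau(\nu)|\;.
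$$
\end{theorem}

This is an approximate duality statement in the sense of Ben-Sasson and Ron-Zewi \cite{BR}. In groups of bounded torsion, stronger statements were derived in \cite{BLR,BDL} from the polynomial Freiman--Ruzsa conjecture, which in that setting is now a theorem of Gowers, Green, Manners and Tao \cite{GGMT}. Our proof does not use any Freiman-type theorem.

\paragraph{Proof and paper overview:}
We prove Theorem \ref{thmdual} in Section \ref{secdual}. In Section \ref{secmain} we derive Theorems \ref{thmmain} and \ref{thmknap} from Lemma \ref{key}, which is proved in Section \ref{seckey}. The idea is to describe the members of a dissociated sequence digit by digit, along a chain of approximate subgroups adapted to the sequence. If consecutive subgroups have indices $2^y$ and $2^{y'}$, we show that only about $(y+y')/\log3$ members have an unpredictable digit at that level. These digits cost $(y'^2-y^2)/\log 3$ bits in total, and the sum telescopes. Theorem \ref{thmdual} is what makes the chain itself cheap to describe.

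The hard part is to show that too many unpredictable digits force a signed sum to be exactly $0$. We first show that the distribution of a suitable random signed sum is uniformly close to the sum of a few of its Fourier terms. These terms need not be positive. We rule out their cancellation at $0$ by viewing their total as a polynomial in a correlation parameter.

\paragraph{Notation:}
We write $G=\Z_N$ and $L=\log N$, where $N$ is always large in terms of all the constants. Norms and convolutions use counting measure. We write $u_A$ for the uniform measure on $A$, $mA$ for the $m$-fold sumset, $H$ for entropy and $H_2$ for the binary entropy function. For a probability measure $w$ put $d_w(z)=\|w-w(\cdot-z)\|_1$, and let $d_A=d_{u_A}$. Then $d_w(x-y)$ is a pseudometric and $d_{w*w'}\leq d_w$. We use Ruzsa's covering lemma \cite{TV}, by which $A$ is covered by $|A+B|/|B|$ translates of $B-B$. We also use the Kaimanovich--Vershik inequality \cite{KV} for independent random variables,
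\begin{equation}\label{KV}
H(X+Y+Z)-H(X+Y)\leq H(X+Z)-H(X)\;.
\end{equation}

\section{Proof of Theorem \ref{thmdual}}\label{secdual}

We identify a random variable $X$ with its law, and set $h(X,m)=\log\sum_\theta|\hat X(\theta)|^{2m}$. We start by showing that if $h$ drops when $m$ is doubled, then it rises when we condition on a difference. This is a Fourier analogue of the fibring inequality of \cite{GGMT}, which Raghavan \cite{Rag} has used in general abelian groups.

\begin{lemma}\label{fibre}
For all $\eps,C>0$ there is $q>0$ such that the following holds whenever $m\geq L/C$. Let $X,Y$ be independent, and let $X_u$ be $X$ conditioned on $X-Y=u$. Then with probability at least $q$ over $u\sim X-Y$,
$$
h(X_u,m)\geq h(X,m)+h(Y,m)-\tfrac12\big(h(X,2m)+h(Y,2m)\big)-\eps L\;.
$$
\end{lemma}

\begin{proof}
The number $Z(X,m)=2^{h(X,m)}/N\in[1/N,1]$ is the probability that $2m$ independent samples of $X$ are \emph{balanced}, meaning that the first $m$ and the last $m$ have the same sum. Put $A=Z(X,m)Z(Y,m)$ and $B=\sqrt{Z(X,2m)Z(Y,2m)}$. Call $u$ good if $Z(X_u,m)\geq N^{-\eps}A/B$, and let $q$ be the probability of this. We may assume that $N^{-\eps}A/B\geq1/N$.

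Take $2m$ independent samples $(x_l,y_l)$ and let $u_l=x_l-y_l$. With probability $A$, both the $x_l$ and the $u_l$ are balanced. By Cauchy--Schwarz, the $u_l$ are balanced with probability at most $B$. Given the $u_l$, H\"older's inequality shows that the $x_l$ are balanced with probability at most $\prod_lZ(X_{u_l},m)^{1/2m}$. If fewer than $\eps m$ of the $u_l$ are good, this product is at most $N^{-\eps/2}A/B$. Hence $A\leq N^{-\eps/2}A+4^mq^{\eps m}$. As $A\geq N^{-2}$, we obtain $q\geq2^{-(2+3C)/\eps}$.
\end{proof}

\begin{lemma}\label{round}
For all $0<\tau,\eta,\eps,\delta<1$ there is $\tau'>0$ such that for every probability measure $\nu$ there is a set $T$ with $\nu(T)\geq N^{-\delta}$ satisfying
$$
|\Spec_{1-\eta}(\nu_T)|\geq N^{-4\eps}|\Spec_\tau(\nu)|\qquad\text{or}\qquad|\Spec_{\tau'}(\nu_T)|\geq N^{\eps/4}|\Spec_\tau(\nu)|\;.
$$
\end{lemma}

\begin{proof}
Let $\Gamma=\Spec_\tau(\nu)$ and $\eps_1=\eps/(10\log(2/\tau))$. Fix an integer $K$ with $2^K\geq\max(4/\delta,4/(\eps_1\eta))$. Then fix $t>K$ so large that a fair coin shows $t+K$ heads before it shows $t-K$ tails with probability at least $1/4$. Put $M=2^t$ and $m_0=\lceil\eps_1L/M\rceil$.

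\smallskip
\noindent\textbf{Step 1: taking sums.}
Let $z_1,\ldots,z_M$ be independent samples of $\nu$, and let $f_j$ be the law of $S_j=z_1+\cdots+z_j$. The function
$$
\phi(x)=\operatorname{Re}\,\E_{\theta\in\Gamma}\,e(\theta x)\big(|\hat\nu(\theta)|/\hat\nu(\theta)\big)^M
$$
is at most $1$, and $\E\phi(S_M)\geq\tau^M$. So $\phi(S_M)\geq\tau^M/2$ with probability at least $\tau^M/2$. With probability at least $1-1/N$ we have $f_M(S_M)\geq N^{-2}$, and then $f_j(S_j)\leq N^{2/M}f_{j+1}(S_{j+1})$ for some $0\leq j<M$. Fix a $j$ for which this inequality and $\phi(S_M)\geq\tau^M/2$ hold together with probability at least $2p$, where $p=\tau^M/(8M)$.

Call $z$ a \emph{neighbour} of $x$ if $f_j(x)\leq N^{2/M}f_{j+1}(x+z)$. The outcomes in which the neighbours of $S_j$ have $\nu$-measure below $p$ contribute at most $p$ to the last probability. Averaging over the value $x_0$ of $S_M-S_j$, we obtain a set $A$ with $f_j(A)\geq p$ such that every $x\in A$ has $\phi(x+x_0)\geq\tau^M/2$ and has neighbours of measure at least $p$. Every $X$ supported on $A$ has $\E_{\theta\in\Gamma}|\hat X(\theta)|\geq\tau^M/2$, and therefore
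$$
h(X,m_0)\geq h_0:=\log|\Gamma|-\eps L/4\;.
$$

\noindent\textbf{Step 2: taking fibres.}
Let $X$ be supported on $A$. A random \emph{$r$-fibre} is the law $X_\sigma$ of $x_1$ given $\sigma=(x_1-x_l)_{l\leq2^r}$, where the $x_l$ are independent samples of $X$. Consider the walk on pairs $(i,r)$ that increases a random coordinate by $1$, and stops when $i=t+K$ or $r=t-K$. Let $Q(i,r)$ be the probability that it stops with $i=t+K$, and put $\Psi(i,r)=h_0+\eps L-4\eps LQ(i,r)$. Call $(i,r)$ \emph{reached} if a random $r$-fibre satisfies
\begin{equation}\label{reach}
h(X_\sigma,2^im_0)\geq\Psi(i,r)-r\eps L/(4t)
\end{equation}
with probability bounded below by a positive constant that does not depend on $X$ or $N$.

The pair $(0,0)$ is reached since $Q(0,0)\geq1/4$. Suppose a non-terminal $(i,r)$ is reached. If half of the fibres satisfying \eqref{reach} also satisfy it for $(i+1,r)$, then $(i+1,r)$ is reached. Otherwise, apply Lemma \ref{fibre}, with $\eps/(4t)$ in place of $\eps$, to two independent fibres from the other half. This produces an $(r+1)$-fibre, and since $2\Psi(i,r)-\Psi(i+1,r)=\Psi(i,r+1)$, the pair $(i,r+1)$ is reached. Thus there is a constant $q>0$ such that for every $X$, some terminal pair satisfies \eqref{reach} with probability at least $q$.

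\smallskip
\noindent\textbf{Step 3: returning to $\nu$.}
We choose $X$ by dependent random choice. Put $R=2^{t-K}$, $\beta_0=2^{-M/\eps_1}$, $q'=q\beta_0/12$ and $p'=q'p^R/2$. Call a tuple \emph{bad} if its common neighbours have measure below $p'$. Let $f=(f_j)_A$, pick $z\sim\nu$, and let $A'$ be the set of $x\in A$ having $z$ as a neighbour. Then $\E f(A')^R\geq p^R$, while the expected $f^{\otimes R}$-measure of the bad $R$-tuples in $A'$ is at most $p'$. So for some $z$, the measure $X=f_{A'}$ is $O(f_j)$ pointwise, and $R$ or fewer samples of $X$ form a bad tuple with probability at most $q'$.

Take the terminal pair $(i,r)$ given by Step 2. Let $\tilde X_\sigma$ denote the $r$-fibres of $f_{j+1}$. Let $P(\sigma)$ and $\tilde P(\sigma)$ be the probabilities of $\sigma$ under $X$ and $f_{j+1}$. By Markov's inequality there is a $\sigma$ satisfying \eqref{reach}, with $\tilde P(\sigma)\leq3P(\sigma)/q$, for which $(x-\sigma_l)_l$ is bad with probability at most $\beta_0/4$ over $x\sim X_\sigma$. We have $P(\sigma)X_\sigma(x)=\prod_lX(x-\sigma_l)$ and $2R/M\leq\delta/2$. Hence every common neighbour $z$ of $(x-\sigma_l)_l$ satisfies $X_\sigma(x)\leq O(N^{\delta/2})\tilde X_\sigma(x+z)$. Multiplying by $\nu(z)$ and summing, we see that every set $E$ with $X_\sigma(E)\geq\beta_0/2$ satisfies
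$$
p'\beta_0/4\leq O(N^{\delta/2})\sum_y\tilde X_\sigma(y)\,\nu(y-E)\;.
$$
So $\nu(T)\geq N^{-\delta}$ for some set of the form $T=y-E$.

It remains to choose $E$. Put $m=2^im_0$, $\beta=(2N)^{-1/2m}\geq\beta_0$ and $\Gamma'=\Spec_\beta(X_\sigma)$, so that $|\Gamma'|\geq2^{h(X_\sigma,m)}/2$. The function $\phi'(x)=\operatorname{Re}\E_{\theta\in\Gamma'}e(\theta x)|\hat X_\sigma(\theta)|/\hat X_\sigma(\theta)$ has mean at least $\beta$ under $X_\sigma$, and $\E_{\theta\in\Gamma'}|\hat\nu_T(\theta)|\geq\min_E\phi'$. If $i=t+K$ then $\beta\geq1-\eta/4$ and $|\Gamma'|\geq N^{-7\eps/2}|\Gamma|/2$, so $E=\{\phi'\geq1-\eta/2\}$ gives the first alternative. If $r=t-K$ then $|\Gamma'|\geq N^{\eps/2}|\Gamma|/2$, so $E=\{\phi'\geq\beta_0/2\}$ gives the second, with $\tau'=\beta_0/4$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmdual}]
Apply Lemma \ref{round} with $\eps=\delta/4$ and with $\delta^2/20$ in place of $\delta$. As long as the second alternative holds, repeat with $(\nu_T,\tau')$ in place of $(\nu,\tau)$. A spectrum has between $1$ and $N$ elements, so the first alternative occurs within $16/\delta+1$ applications.
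\end{proof}

\section{Proof of Theorems \ref{thmmain} and \ref{thmknap}}\label{secmain}

From now on $N$ is prime. For a symmetric probability measure $w$ put $D(w)=1/\|w\|_\infty$. Call $w$ \emph{$\gamma$-flat} if $|\supp w+\supp w|\leq N^\gamma D(w)$. One should think of $w$ as the uniform measure on a subgroup, and of the map $\pi$ below as choosing coset representatives. Our key lemma is the following.

\begin{lemma}\label{key}
For every $0<\eps<1$ there is $0<\alpha<\eps$ such that the following holds for every small enough $\gamma>0$ and every large prime $N$. Let $\F\subseteq G^k$ be a nonempty family of dissociated sequences. Let $w$ be $\gamma$-flat with $D=D(w)>N^\alpha$, and let $\pi:G\to G$ satisfy $d_w(x-\pi(x))\leq\gamma$ for all $x$. Then there are $\F'\subseteq\F$ with $|\F'|\geq2^{-\gamma L^2}|\F|$, a $\gamma$-flat $w'$ with $D'=D(w')<N^{-\alpha}D$, and $I\subseteq[k]$ with
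$$
|I|\log3\leq\log(N/D)+\log(N/D')+2\eps L\;,
$$
having the following property. If $j\notin I$, then for any given $a_1,\ldots,a_{j-1}$ and $\pi(a_j)$, the values of $a_j$ occurring in $\F'$ are covered by $N^{5\sqrt\gamma}$ sets of $d_{w'}$-diameter at most $\gamma20^{-1/\gamma}$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thmmain}]
The greedy argument gives both lower bounds. A dissociated subset of $[n]$ has fewer than $2\log n$ elements, so it remains dissociated modulo a prime $N$ between $2n\log n$ and $4n\log n$. A dissociated sequence in $G$ has length $k\leq L$. It is therefore enough to show that the family $\F_0$ of all such sequences of length $k$ satisfies $\log|\F_0|\leq(1/\log3+O(\eps))L^2$.

We first attach a map $\pi$ to every $w$. Let $B(r)=\{z:d_w(z)\leq r\}$. By the pigeonhole principle there is $r\in[\gamma20^{-1/\gamma},\gamma]$ with $|B(10r)|\leq N^\gamma|B(r/2)|$. Take a maximal set of points at pairwise distances greater than $r$, and let $\pi$ send each point of $G$ to a nearest one. Then $\pi$ moves points by at most $r$. By comparing volumes, $\pi$ takes at most $N^\gamma$ values on any ball of radius $4r$.

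Start with $w_0=u_G$, for which $\pi_0$ is constant, and apply Lemma \ref{key} repeatedly. Let $\F_{i+1},w_{i+1},I_i$ be its output for $\F_i,w_i,\pi_i$, and let $r_i$ be the radius chosen for $w_i$. After $m\leq1/\alpha$ steps we have $D(w_m)\leq N^\alpha$. Put
$$
U_i=\{z:d_{w_l}(z)\leq2r_l\text{ for all }l\leq i\}\qquad\text{and}\qquad y_i=\log(N/|U_i|)\;.
$$
Then $0=y_0\leq\cdots\leq y_m\leq L$. Since $U_i\subseteq\supp w_i+\supp w_i$, we have $\log(N/D(w_i))\leq y_i+\gamma L$, and so $|I_i|\log3\leq y_i+y_{i+1}+3\eps L$.

A set $C$ on which $\pi_0,\ldots,\pi_i$ are constant lies in a translate of $U_i$. As each $\pi_l$ with $l\leq i$ takes at most $N^\gamma$ values on $2U_i$, it follows that $|2U_i|\leq N^{\gamma i}|U_i|$. Let $Y$ be a maximal subset of $C$ with pairwise $d_{w_{i+1}}$-distances greater than $4r_{i+1}$. The sets $y+U_{i+1}$, $y\in Y$, are disjoint and lie in a translate of $2U_i$. Hence $\pi_{i+1}$ takes at most $N^\gamma|Y|\leq N^{\gamma(i+1)}2^{y_{i+1}-y_i}$ values on $C$.

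We now describe a member of $\F_m$ by listing $\pi_1(a_j),\ldots,\pi_m(a_j),a_j$ for $j=1,\ldots,k$ in turn. If $j\in I_i$, we have just bounded the number of choices for $\pi_{i+1}(a_j)$. If $j\notin I_i$, Lemma \ref{key} leaves at most $N^{6\sqrt\gamma}$ choices. At the end there are at most $|U_m|\leq N^{\alpha+\gamma}$ choices for $a_j$. Thus
$$
\log|\F_0|\leq\sum_{i<m}\frac{(y_i+y_{i+1}+3\eps L)(y_{i+1}-y_i)}{\log3}+O\Big(\alpha+\frac{\sqrt\gamma}{\alpha^2}\Big)L^2\leq\frac{L^2}{\log3}+O(\eps)L^2\;,
$$
where the last inequality holds provided $\gamma$ is small enough.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmknap}]
The distinct parts of a knapsack partition form a dissociated set, and their multiplicities satisfy $\prod(m_i+1)\leq n+1$. The sum of $\prod(m_i+1)^{-2}$ over all finite sequences of positive integers is $\sum_{k\geq0}(\pi^2/6-1)^k<3$. So there are at most $3(n+1)^2f(n)$ knapsack partitions. Conversely, a dissociated set with elements at most $n/(4\log n)$ has sum $s<n/2$, and adding the part $n-s$ gives a knapsack partition of $n$. This map is injective, so the result follows from Theorem \ref{thmmain}.
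\end{proof}

\section{Proof of Lemma \ref{key}}\label{seckey}

We first prove a simple claim and three lemmas.

\begin{claim}\label{flat}
For nonempty sets $A_l,A'_l\subseteq G$ we have
$$
\|u_{A_1}*\cdots*u_{A_r}\|_\infty\cdot|A'_1+\cdots+A'_r|\leq\prod_l|A_l+A'_l|/|A_l|\;.
$$
\end{claim}

\begin{proof}
Let $X\subseteq\prod A_l$ consist of the tuples with a given sum, and let $Y\subseteq\prod A'_l$ contain one tuple for each possible sum. Addition maps $X\times Y$ injectively into $\prod(A_l+A'_l)$.
\end{proof}

The first lemma finds in every measure a large piece whose spectrum is controlled by an approximate subgroup. The point is that this subgroup comes from a short list, whose length is governed by a constant $\chi$ that can be taken much smaller than $c$.

\begin{lemma}\label{regular}
Let $0<\delta,\tau,\eta,\chi<1$ and $c=\delta^2/8$. There is a family $\mathcal P$ of at most $2^{\chi L^2}$ pairs $(P,B)$ of symmetric sets containing $0$, each satisfying
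$$
|6P|\leq N^\delta|P|\;,\qquad|2B|\leq N^\delta|B|\;,\qquad d_P\leq\eta\text{ on }B\;,
$$
with the following property. For every probability measure $\nu$ there are a set $T$ with $\nu(T)\geq N^{-\delta}$ and a pair $(P,B)\in\mathcal P$ with $T-T\subseteq B$, such that every measure $\mu\leq N^c\nu_T$ of mass at most $1$ satisfies
\begin{equation}\label{spec}
|\Spec_\tau(\mu)|\leq N^{1+\delta}/|P|\;.
\end{equation}
\end{lemma}

We will use an inequality of Regev and Stephens-Davidowitz \cite{RS}. It states that if $\mathcal L\subseteq\mathbb R^r$ is a lattice and $\varrho(x)=\sum_{v\in\mathcal L+x}e^{-\pi|v|^2}$, then for all $x,y\in\mathbb R^r$,
\begin{equation}\label{RS}
\varrho(x)^2\varrho(y)^2\leq\varrho(0)^2\varrho(x+y)\varrho(x-y)\;.
\end{equation}

\begin{proof}[Proof of Lemma \ref{regular}]
Let $Y$ be a random integer with $\Pr(Y=m)$ proportional to $e^{-\pi m^2/M^2}$. Choose $M$, then $m_1$, and decrease $\tau$ if necessary, so that
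\begin{equation}\label{gauss}
\Pr(Y=0)+\Pr(|Y|>m_1)+\tau^2\leq2^{-5/\chi}\;.
\end{equation}
The function $g(x)=\E e(Yx)$ is a periodized Gaussian. It is positive, and both $1-g(x)^2$ and $-\log g(x)$ are within constant factors of $|1-e(x)|^2$. Let $\delta_1>0$ be small. The implied constants below may depend on all the other constants, but not on $\delta_1$.

Among all $K\geq1$ and probability measures $\mu_0\leq K\nu$, choose a pair maximizing $|\Spec_\tau(\mu_0)|K^{-2/\delta}$ up to a factor of $2$. Put $S=|\Spec_\tau(\mu_0)|$. Then $K\leq(2N)^{\delta/2}$. A measure with nonempty spectrum has mass at least $\tau$, so after normalizing we see that for $K'\geq1$,
\begin{equation}\label{maximal}
|\Spec_\tau(\mu)|=O(K'^{2/\delta}S)\qquad\text{whenever $\mu\leq K'K\nu$ has mass at most $1$.}
\end{equation}
Theorem \ref{thmdual} gives a probability measure $\mu_1\leq N^{\delta_1}\mu_0$ such that $\Gamma=\Spec_{1-\delta_1}(\mu_1)$ has size at least $N^{-\delta_1}S$.

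Let $z_1,z_2,\ldots$ be independent, each being the difference of two independent samples of $\mu_1$. Put $s=\lfloor\chi L/4\rfloor$, and for $s\leq r\leq2s$ define
$$
Z_r=\sum_\theta\prod_{l\leq r}g(\theta z_l)^2\;,\qquad Z'_r=\sum_\theta\prod_{l\leq r}g(\theta z_l)\;,\qquad\Xi_r=-\E_{\theta\in\Gamma}\log\prod_{l\leq r}g(\theta z_l)^2\;.
$$
We have $\E g(\theta z_l)=\E_Y|\hat\mu_1(Y\theta)|^2$. By \eqref{gauss}, this is at most $2^{-5/\chi}$ unless $m\theta\in\Spec_\tau(\mu_1)$ for some $m\in[m_1]$. Since $N$ is prime, \eqref{maximal} gives $\E Z'_r\leq1+m_1|\Spec_\tau(\mu_1)|\leq N^{O(\delta_1)}|\Gamma|$. In the other direction, $\log Z_r\geq\log|\Gamma|-\Xi_r$ by Jensen's inequality, and $\E\,\Xi_r=O(\delta_1L)$. Hence the nonnegative variable $\log(Z'_r/Z_r)$ has mean $O(\delta_1L)$, and for some $r<2s$ the nonnegative variable $\log(Z_r/Z_{r+1})$ has mean $O(\delta_1)$. By Markov's inequality we can fix $z_1,\ldots,z_r$ so that
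$$
\Xi_r=O(\delta_1L)\;,\qquad\log(Z'_r/Z_r)=O(\delta_1L)\;,\qquad\E_{z_{r+1}}\log(Z_r/Z_{r+1})=O(\delta_1)\;.
$$
Let $f$ be the law of $\sum_{l\leq r}Y_lz_l$, where the $Y_l$ are independent copies of $Y$. It is symmetric and largest at $0$, with $f(0)=Z'_r/N$ and $\|f\|_2^2=Z_r/N$. By Parseval's identity the three estimates imply, with $z=z_{r+1}$, that
$$
f(0)\geq N^{-1-O(\delta_1)}S\;,\qquad\|f\|_2^2\geq N^{-O(\delta_1)}f(0)\;,\qquad\E_z\|f-f(\cdot-z)\|_2^2=O(\delta_1)\|f\|_2^2\;.
$$

Consider the level sets $P_t=\{f^2>t\}$. We have $\int|P_t|\,dt=\|f\|_2^2$ and
$$
\E_z\int|P_t\triangle(P_t+z)|\,dt=\E_z\|f^2-f^2(\cdot-z)\|_1=O(\sqrt{\delta_1})\|f\|_2^2\;.
$$
The range $\sqrt t\leq\|f\|_2^2/2$ contributes at most half of the first integral. The range $|P_t|\leq\|f\|_2^2/(4f(0)^2)$ contributes at most a quarter. So some level set $P$ has $\E_zd_P(z)=O(\sqrt{\delta_1})$ and $|P|\geq N^{-O(\delta_1)}/f(0)$, and satisfies $f\geq N^{-O(\delta_1)}f(0)$ on $P$. Applying \eqref{RS} to the lattice $M^{-1}\{v\in\Z^r:\sum v_lz_l=0\}$ gives $f(x+y)\geq f(x)^2f(y)^2/f(0)^3$. Thus $f\geq N^{-O(\delta_1)}f(0)$ on $6P$, and $|6P|\leq N^{O(\delta_1)}/f(0)$. It follows that $|6P|\leq N^\delta|P|$ and $|P|\leq N^{1+O(\delta_1)}/S$.

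By the pigeonhole principle there is $1\leq i\leq1/\delta+1$ such that $B=\{d_P\leq\eta2^{-i}\}$ has $|2B|\leq N^\delta|B|$. Take the least such $i$. The pair $(P,B)$ is determined by $z_1,\ldots,z_r$ and $|P|$, so at most $2^{\chi L^2}$ pairs arise. Provided $\delta_1$ is small, some $d_P$-ball $T$ of radius $\eta2^{-i-1}$ has $\mu_1(T)\geq1/2$. Then $T-T\subseteq B$ and $\nu(T)\geq N^{-\delta_1}/(2K)\geq N^{-\delta}$. Finally, \eqref{maximal} with $K'=2N^{c+\delta_1}$ gives \eqref{spec}.
\end{proof}

The second lemma says that random translates of three functions are almost orthogonal at almost every point, unless one of the functions correlates with its own translates by $2P$.

\begin{lemma}\label{step}
In the setting of Lemma \ref{regular}, let $p\geq2/\delta$ be a multiple of $4$, and suppose that $\tau\leq(\delta/6)^p/4$ and $\eta\leq1/2$. Let $v_{-1},v_0,v_1$ map $G$ to a finite dimensional Hilbert space, and put $M=\max_\xi\|v_\xi\|_p$. Then either
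\begin{equation}\label{corr}
\sum_{z\in2P}|\langle v_\xi(x),v_\xi(x+z)\rangle|\geq N^{-3\delta}|P|M^2\qquad\text{for some $\xi$ and $x$,}
\end{equation}
or all $a$ outside a set of $\nu_T$-measure at most $6N^{-c}$ satisfy
\begin{equation}\label{orth}
\sum_{\xi\neq\xi'}\Big\|\,|\langle v_\xi(\cdot-\xi a),v_{\xi'}(\cdot-\xi'a)\rangle|^{1/2}\Big\|_p\leq\delta M\;.
\end{equation}
\end{lemma}

\begin{proof}
Suppose the second alternative fails. Then for two of the functions, say $v$ and $v'$, and some $m\in\{\pm1,\pm2\}$, there is a probability measure $\mu\leq N^c\nu_T$ on whose support $\sum_x|\langle v(x),v'(x-ma)\rangle|^{p/2}\geq4\tau M^p$. Put $V=(v\otimes\bar v)^{\otimes p/4}$ and define $V'$ likewise, so that $\langle V(x),V'(x')\rangle=|\langle v(x),v'(x')\rangle|^{p/2}$. Fix $a_0\in T$, and let $V_y=V1_{y+P}$ and $V'_y=V'1_{y-ma_0+P}$. Since $|P\cap(P+m(a-a_0))|\geq|P|/2$ for $a\in T$,
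$$
\sum_y\E_{a\sim\mu}\sum_x\langle V_y(x),V'_y(x-ma)\rangle\geq2\tau|P|M^p\;.
$$
Both $\sum_y\|V_y\|_2^2$ and $\sum_y\|V'_y\|_2^2$ are at most $|P|M^p$. Let $\Pi$ be the projection onto the frequencies $\theta$ with $m\theta\in\Spec_\tau(\mu)$. The other frequencies contribute at most $\tau|P|M^p$, so Cauchy--Schwarz gives $\sum_y\|\Pi V_y\|_2^2\geq\tau^2|P|M^p$. By \eqref{spec}, the kernel of $\Pi$ is bounded by $N^\delta/|P|$. Therefore
$$
\tau^2N^{-\delta}|P|M^p\leq\sum_x\sum_{z\in2P}|\langle v(x),v(x+z)\rangle|^{p/2}\leq\sum_x|v(x)|^{p-2}\sum_{z\in2P}|\langle v(x),v(x+z)\rangle|\;,
$$
where the last step uses the AM--GM inequality and the symmetry of $2P$. As $\sum_x|v(x)|^{p-2}\leq N^{2/p}M^{p-2}$, we obtain \eqref{corr}.
\end{proof}

The third lemma couples two bits so that their difference has large entropy. It plays the role of the sumset inequality of Woodall and of Hajela and Seymour \cite{HS} for subsets of the cube, but it depends on a parameter that we can later vary. For a bit $b$ of mean $q$, let $\sigma_q(b)=2(b-q)$ if $|2q-1|\leq3/5$, and let $\sigma_q(b)=0$ otherwise. For real $|\zeta|\leq3/8$, the \emph{$\zeta$-coupling} of bits $b,b'$ of means $q,q'$ is
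\begin{equation}\label{coupling}
\Pr(b,b')=\Pr(b)\Pr(b')\big(1+\zeta\sigma_q(b)\sigma_{q'}(b')\big)\;.
\end{equation}
This is a coupling because $\sigma_q$ has mean $0$ and $|\sigma_q|\leq8/5$.

\begin{lemma}\label{bits}
If $\zeta=-1/3$ then $H(b-b')\geq\log3-2+H_2(q)+H_2(q')$.
\end{lemma}

\begin{proof}
Put $u=2q-1$, $u'=2q'-1$ and $g=\sqrt{(1-u^2)(1-u'^2)}$. The covariance of the bits is $-t$, where $t=g^2/12$ if $|u|,|u'|\leq3/5$ and $t=0$ otherwise.

\smallskip
\noindent\textbf{Case 1:} Assume $g\leq4/5$. We have $H_2(q)+H_2(q')-H(b-b')=I(b;b')+H(b\mid b-b')$. If $t=0$ the mutual information vanishes. Otherwise the $\chi^2$ bound gives $I(b;b')\leq\log(1+g^2/9)\leq2t$. Since $H_2(x)\leq2\sqrt{x(1-x)}$, the second term is at most $2\sqrt{\Pr(0,0)\Pr(1,1)}\leq2(g/4-t)$. The total is at most $2/5<2-\log3$.

\smallskip
\noindent\textbf{Case 2:} Assume $g>4/5$, so that $t=g^2/12$. Put $x=(u-u')^2/4$ and $y=(u+u')^2/4$. Then $x+y\leq1-g<1/5$, and
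$$
m:=\Pr(b\neq b')=\tfrac23+\tfrac16x-\tfrac56y+\tfrac16(x-y)^2\;.
$$
Thus $-5y/6\leq m-2/3\leq(x+y)/5$. By convexity, $1/m\leq3/2+5y/2$ and $1/m^3\leq27/8+24y$. The function $d(v)=(1-H_2(\frac{1+v}2))\ln2=\sum_{i\geq1}\frac{v^{2i}}{2i(2i-1)}$ lies between $v^2/2$ and $v^2/2+v^4/5$. The chain rule and the $\chi^2$ bound now give
\begin{align*}
(\log3-H(b-b'))\ln2&\leq\tfrac92(m-\tfrac23)^2+m\,d(\sqrt x/m)\\
&\leq\tfrac{25}8y^2+0.04(x+y)+x(\tfrac34+\tfrac54y)+\tfrac15x^2(\tfrac{27}8+24y)\\
&\leq0.885x+\tfrac{25}8y(x+y)+0.04(x+y)\leq x+y\leq d(u)+d(u')\;.\qedhere
\end{align*}
\end{proof}

We now turn to the proof of Lemma \ref{key}, which occupies the rest of the paper.

\paragraph{The constants.}
For an outcome $\xi=b-b'$ of a $\zeta$-coupling, let its \emph{information} $\iota$ be $\min(C,-\log\Pr(\xi))$, rounded down to a multiple of $\eps/100$. By Lemma \ref{bits} and uniform continuity, we can choose $C\geq1$ and a closed interval $J\subseteq(-3/8,0)$ of positive length so that for all $\zeta\in J$ and all $q,q'$,
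\begin{equation}\label{info}
\E\iota\geq\log3-2+H_2(q)+H_2(q')-\eps/10\;.
\end{equation}
We then choose $1/m_0,\kappa,\alpha,\gamma$ in this order, each small enough in terms of the previous constants. We put $\delta=\gamma^5$, take $p$ as in Lemma \ref{step}, and finally choose $\tau,\eta,\chi$ small enough in this order. Until the last step of the proof, $\zeta$ is one of the $k+1$ Chebyshev nodes of $J$. Recall that $k\leq L$.

\paragraph{The candidates for $w'$.}
Let $a$ be uniform in $\F$ and put $\bar a_j=\pi(a_j)$. Consider the law of $a_j$ given $a_1,\ldots,a_{j-1},\bar a_j$. Apply Lemma \ref{regular} to it repeatedly, each time conditioning on the part not yet covered. Every atom has mass at least $N^{-k}$, so this splits the support into at most $N^{2\delta}$ pieces. Let $T_j$ be the piece containing $a_j$, and let $(P_j,B_j)$ be its pair. We call $(a_1,\ldots,a_{j-1},\bar a_j,T_j)$ the \emph{history} at step $j$, and write $\mu_j$ for the law of $a_j$ given the history.

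The following definitions are made for each fixed $a$. For $R\subseteq[k]$, let $\rho(R)\leq2L$ be the entropy of a sum of independent uniform elements of the sets $P_j\times B_j$, $j\in R$. By \eqref{KV}, the increment $\rho(j|R)=\rho(R\cup\{j\})-\rho(R)\geq0$ is nonincreasing in $R$. Put
$$
I_R=\{j:\rho(j|R)>\gamma L\}\qquad\text{and}\qquad I^*_R=\{j:\rho(j|R)>3\sqrt\gamma L\}\;.
$$
Call $R$ \emph{admissible} if $\rho(R)\geq\gamma L|R|$. Such a set has at most $2/\gamma$ elements, and it stays admissible when an element of $I_R$ is added. Let $w_j=u_{P_j}*u_{P_j}$, let $w_R$ be the convolution of the $w_j$ with $j\in R$, and let $D_R=D(w_R)$. An admissible $R$ is \emph{small} if $D_R<N^{-\alpha}D$, and \emph{large} otherwise. In particular $\emptyset$ is small. Consider the condition
\begin{equation}\label{H}
|I^*_R|\log3>2\log(N/D)+\log(D/D_R)+2\eps L\qquad\text{for every small }R\;.
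\end{equation}

Suppose \eqref{H} fails for at least half of $\F$. Pass to a subfamily $\F'$ of density at least $2^{-\gamma L^2}$ on which the offending set $R$, its pairs $(P_l,B_l)$, and $I=I_R^*$ are fixed. By Claim \ref{flat}, $w'=w_R$ is $\gamma$-flat. Put $B=\sum_{l\in R}B_l$, and note that $d_{w'}\leq2\eta/\gamma$ on $B$. If $j\in R$ then $B_j\subseteq B$. If $j\notin I\cup R$, then Claim \ref{flat} gives $\log|B+B_j|-\log|B|\leq\rho(j|R)+(|R|+1)\delta L\leq4\sqrt\gamma L$. So for every $j\notin I$ the set $B_j$, and hence also $T_j$, is covered by $N^{4\sqrt\gamma}$ translates of $2B$. There are at most $N^{2\delta}$ pieces, so the conclusion of Lemma \ref{key} holds.

We may therefore assume that \eqref{H} holds for at least half of $\F$. We will derive a contradiction.

\paragraph{A random signed sum.}
We first approximate the sets $I_R$ by a short list.

\begin{claim}\label{net}
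For every $a$ there is a family $\mathcal I$ of $(\log L)^{O(1)}$ subsets of $[k]$ such that for every admissible $R$, some $I\in\mathcal I$ satisfies $I_R^*\subseteq I$ and $|I\setminus I_R|\leq\gamma L$.
\end{claim}

\begin{proof}
Put $I(S)=\{j:\rho(j|S)>\sqrt\gamma L\}$. There are $L^{O(1)}$ sets $I(S)\setminus I_R$ with $R,S$ admissible. By random sampling, some set $X$ of at most $(\log L)^2$ indices meets all of those having more than $\gamma L$ elements. Let $\mathcal I$ consist of the sets $I(S)$ with $S\subseteq X$ admissible. Given $R$, start with $S=\emptyset$, and keep adding elements of $X\cap I(S)\setminus I_R$ until none is left. Then $|S|\leq2/\sqrt\gamma$ and $|I(S)\setminus I_R|\leq\gamma L$. If $j\notin I(S)$ then $\rho(j|R)\leq|S|\gamma L+\rho(j|S)\leq3\sqrt\gamma L$.
\end{proof}

Let $b$ be uniform in $\{0,1\}^k$, let $Z\sim w$ be independent of it, and put $x=Z+\sum_lb_l\bar a_l$. We will draw two coupled samples $b,b'$ from the law of $b$ given $x$, one coordinate at a time and starting from the last. Let $q_j(y)$ be the probability that $b_j=1$ given $Z+\sum_{l\leq j}b_l\bar a_l=y$, or $1/2$ if this is undefined.

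A \emph{state} is a triple $s=(y,y',(n_I)_{I\in\mathcal I})$. At time $k$ we start from $(x,x,0)$. Step $j$ leads from time $j$ to time $j-1$. In it we draw a \emph{branch} $\beta=(b_j,b'_j)$ from the $\zeta$-coupling with means $q_j(y)$ and $q_j(y')$. We let $\xi_j=b_j-b'_j$, let $\iota_j$ be its information, and move to
$$
s_\beta=\big(y-b_j\bar a_j,\ y'-b'_j\bar a_j,\ (n_I+\iota_j1_{j\in I})_{I}\big)\;.
$$
Only branches of positive probability are considered. A path is \emph{valid} if at time $0$ we have $n_I\geq|I|\log3-2\log(N/D)-\eps L/2$ for all $I\in\mathcal I$.

\begin{claim}\label{valid}
The path is valid with probability at least $1-N^{-\kappa}$.
\end{claim}

\begin{proof}
Let $\ell_j=\log(2\Pr(b_j\mid s))$, where $s$ is the state at time $j$, and define $\ell'_j$ likewise. Then $\sum_j\ell_j=\log(2^k\Pr(b\mid x))\leq-\log(D\Pr(x))$. Except with probability $N^{-\eps/10}$, this bound is at most $\log(N/D)+\eps L/10$, and it applies to $\sum_j\ell'_j$ as well. Fix $I\in\mathcal I$ and let $Y_j=1_{j\in I}(\iota_j-\log3)+\ell_j+\ell'_j$. Given the steps already taken, $\E Y_j\geq-\eps/10$ by \eqref{info}, and $\E2^{|Y_j|/2}=O_\eps(1)$. The usual exponential moment bound gives $\sum_jY_j\geq-\eps L/5$ except with probability $N^{-\Omega_\eps(1)}$. A union bound over $I$ completes the proof.
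\end{proof}

Let $F_j^s(z)$ be the probability that the path started from $s$ at time $j$ is valid and has $\sum_{l\leq j}\xi_la_l=z$. Writing $\xi_\beta$ and $\iota_\beta$ for the values attached to a branch, we have
\begin{equation}\label{rec}
F_j^s=\sum_\beta\Pr(\beta)F_{j-1}^{s_\beta}(\cdot-\xi_\beta a_j)\;.
\end{equation}
Crucially, once $s,\zeta,\mathcal I$ are given, everything on the right except $a_j$ is determined by the history at step $j$.

If \eqref{H} holds, then by Claim \ref{net} every valid path from a starting state satisfies
\begin{equation}\label{total}
\sum_{l\in I_R}\iota_l\geq\log(D/D_R)+\eps L\qquad\text{for every small }R\;.
\end{equation}
Call a state at time $j$ \emph{$R$-rich} if every valid path from it satisfies $\sum_{l\in I_{R'},\,l\leq j}\iota_l\geq\log(D/D_{R'})+\eps L/4$ for every small $R'\supseteq R$. Since $I_{R'}\subseteq I_R$, a state is $R$-rich whenever it is reached from a starting state by steps whose total information over $I_R$ is at most $3\eps L/4$.

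\paragraph{Choosing the sequence $a$.}
We need two properties of $a$. For the first, a \emph{test} consists of
\begin{itemize}
\item a product $W(\theta)$ of at most $2/\gamma$ factors of the form $\hat u_P(\theta-\theta')^2$,
\item a convolution $\lambda$ of at most $\gamma^{-2}$ measures of the form $u_{2P}$,
\item a decision whether or not to \emph{truncate},
\end{itemize}
where the sets $P$ come from $\mathcal P$. For a state $s$ at time $j$, put $\Lambda^s=\Spec_{N^{-\kappa}}(F_j^s)$. Let $g^s$ be the function with Fourier transform $W\hat F_j^s$, multiplied by $1_{G\setminus\Lambda^s}$ if we truncate. Let $v^s(z)=g^s(z+\cdot)\in L^2(\lambda)$. At step $j$, from the state $s$, we apply Lemma \ref{step} to $\mu_j$, $P_j$ and the three functions
$$
v_\xi=\sum_{\beta:\,\xi_\beta=\xi}\Pr(\beta)\,v^{s_\beta}\;.
$$
The step is \emph{unlucky} if \eqref{corr} fails and \eqref{orth} also fails for $a_j$.

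A \emph{run} consists of $\zeta$, a family $\mathcal I$ of the size in Claim \ref{net}, an interval of times, the state at its smallest time, a branch for each step, and a test for each step, where the test changes at most $4\gamma^{-3}$ times. These data do not refer to $a$, and there are at most $2^{8\chi\gamma^{-5}L^2+o(L^2)}$ runs. In a fixed run, the state at time $j$ can be computed from the history at step $j$. So step $j$ is unlucky with conditional probability at most $6N^{-c}$, and the run has $\delta L$ unlucky steps with probability at most $2^k(6N^{-c})^{\delta L}$. Provided $\chi$ is small, all but $o(|\F|)$ sequences therefore satisfy the following.
\begin{enumerate}
\item[(A)] Every run has fewer than $\delta L$ unlucky steps.
\end{enumerate}

Choose $\F_1\subseteq\F$ of density $2^{-o(L^2)}$ on which \eqref{H} and (A) hold and the family $\mathcal I$ of Claim \ref{net} is fixed. Now let $a$ be uniform in $\F_1$, keeping the old pieces and the old measures $\mu_j$. Let $\mu'_j$ be the new law of $a_j$ given the history, and let $\mu''_j$ be its restriction to the set where $\mu'_j\leq N^c\mu_j$. By the chain rule, the expected relative entropies of $\mu'_j$ with respect to $\mu_j$ sum to $o(L^2)$. So with probability $1-o(1)$, only $o(L)$ indices have $\mu''_j(a_j)=0$. Put
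$$
\Lambda_j=\{\theta:|\hat\mu''_j(m\theta)|\geq2\tau\text{ for some }m\in[m_0]\}\;.
$$

For a frequency $\theta$ and a state $s$ at time $j$, let $z_\xi=\sum_{\beta:\,\xi_\beta=\xi}\Pr(\beta)\hat F_{j-1}^{s_\beta}(\theta)$, so that $\hat F_j^s(\theta)=\sum_\xi z_\xi e(\xi\theta a_j)$. Call the step \emph{coherent} if two nonzero terms of this sum have arguments within $1/m_0$ of each other. This confines $e(\theta a_j)$ to four arcs of length $O(1/m_0)$. If $\theta\notin\Lambda_j$, the Erd\H{o}s--Tur\'an inequality shows that this event has $\mu''_j$-measure $O(1/m_0)$. There are at most $N^6$ ways to choose $\theta$, $\zeta$, and a path given by its final state and its branches. Provided $m_0$ is large we have $2^kO(1/m_0)^{\eps L/(20C)}\leq N^{-7}$. So we can fix $a\in\F_1$ that also satisfies the following.
\begin{enumerate}
\item[(B)] For every $\theta$, every path has at most $\eps L/(10C)$ coherent steps $j$ with $\theta\notin\Lambda_j$.
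\end{enumerate}
From now on $a$ is fixed.

\paragraph{The distribution of the signed sum.}
The next three claims show that $F_j^s$ has few large Fourier coefficients, that it is spread out, and that its small coefficients are negligible pointwise. Each is proved by following a single path on which some norm stays large. For an admissible $R$, let
$$
\Lambda(R)=\{\theta:\text{for every small $R'\supseteq R$ there is $l\in I_{R'}$ with $\theta\in\Lambda_l$}\}\;.
$$
An \emph{$R$-multiplier} is a function of the form $W(\theta)=\prod_{l\in R}\hat w_l(\theta-\theta_l)\geq0$. It is the Fourier transform of a function bounded in modulus by $w_R$, and so $\sum_\theta W(\theta)\leq N/D_R$.

\begin{claim}\label{few}
If $s$ is $R$-rich then $\Lambda^s\subseteq\Lambda(R)$. Furthermore, every $R$-multiplier $W$ satisfies $\sum_{\theta\in\Lambda(R)}W(\theta)\leq N^{1+2\alpha}/D$.
\end{claim}

\begin{proof}
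Let $\kappa_0>0$ be small in terms of $C$ and $m_0$. At a step $l$ that is not coherent, from a state $s'$, put $M=\max_\beta2^{-\kappa_0\iota_\beta}|\hat F_{l-1}^{s'_\beta}(\theta)|$ and $t=\sum_{\xi\neq\xi'}\Pr(\xi)\Pr(\xi')$. Then $|z_\xi|\leq\Pr(\xi)2^{\kappa_0\iota}M$ and $\E\iota=O(Ct)$, so
$$
|\hat F_l^{s'}(\theta)|^2\leq M^2\Big((\E2^{\kappa_0\iota})^2-(1-\cos(1/m_0))t\Big)\leq M^2\;.
$$
Thus some branch multiplies $|\hat F(\theta)|$ by at least $2^{\kappa_0\iota}$. At a coherent step, some branch does not decrease it. If $\theta\in\Lambda^s$, we obtain in this way a valid path from $s$ whose incoherent steps have total information at most $\kappa L/\kappa_0\leq\eps L/10$. By (B), its steps $l$ with $\theta\notin\Lambda_l$ have total information at most $\eps L/5$. As $s$ is $R$-rich, it follows that $\theta\in\Lambda(R)$.

For the second assertion, draw $\theta'$ from the probability distribution $|P_l|\hat w_l/N$. For $z\in T_l-T_l$ we have $\E|1-e(\theta'z)|^2=d_{P_l}(z)\leq\eta$. Provided $m_0\sqrt\eta\leq\tau/2$, it follows that if $|\hat\mu''_l(m\theta)|\geq2\tau$ with $m\in[m_0]$, then $|\hat\mu''_l(m(\theta-\theta'))|\geq\tau$ with probability at least $1/2$. By \eqref{spec}, $1_{\Lambda_l}$ is therefore bounded by a nonnegative combination of translates of $\hat w_l$, of total weight at most $2m_0N^\delta$. If $R$ is small then $\Lambda(R)\subseteq\bigcup_{l\in I_R}\big(\Lambda_l\cap\Lambda(R\cup\{l\})\big)$. So the sum in question is at most $2km_0N^\delta$ times such a sum for some $R\cup\{l\}$ with $l\in I_R$. After at most $2/\gamma$ repetitions $R$ is large, and then the sum is at most $N^{1+\alpha}/D$.
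\end{proof}

\begin{claim}\label{spread}
If $s$ is an $R$-rich state at time $j$, then $\|F_j^s*w_R\|_\infty\leq N^{2\alpha}/D$.
\end{claim}

\begin{proof}
We may assume that $F_j^s\neq0$. We build a run, enlarging $R$ as we go, and follow the quantity $\|F*w_R\|_p$. The test is $W=\hat w_R$ with trivial $\lambda$ and no truncation, so the $v_\xi$ are nonnegative scalar functions. By \eqref{rec}, the quantity before step $l$ is $\|\sum_\xi v_\xi(\cdot-\xi a_l)\|_p\leq3M$, where $M=\max\|v_\xi\|_p$.

If $l\notin I_R$, or if the step is unlucky, we take a branch on which the quantity does not decrease. Otherwise one of \eqref{corr} and \eqref{orth} holds. Suppose \eqref{orth} holds. A sum of three nonnegative numbers is at most their maximum plus their pairwise geometric means, so the quantity is at most $(3^{1/p}+\delta)M$. Since $\|v_\xi\|_p\leq\Pr(\xi)\max_{\beta:\,\xi_\beta=\xi}\|v^{s_\beta}\|_p$, some branch multiplies it by at least $2^{\iota-O(\delta)}$. Suppose instead that \eqref{corr} holds. Then $\sum_{z\in2P_l}v_\xi(y+z)\geq N^{-3\delta}|P_l|M$ for some $y$. As $1_{2P_l}\leq1_{4P_l}*w_l$, we get $\|v_\xi*w_l\|_\infty\geq N^{-4\delta}M$. We then add $l$ to $R$, and on some branch we lose a factor of only $N^{O(\delta)}$.

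We stop when $R$ is large or the time is $0$. Let $R'$ be the final set. The final quantity is at most $N^{1/p}/D_{R'}$, and all the losses together amount to a factor of $N^{O(\delta/\gamma)}$. If $R'$ is large we are done. Otherwise the path is valid, and by (A) we gained at all but $\delta L+2/\gamma$ of its steps in $I_{R'}$. Since $s$ is $R$-rich, these gains amount to a factor of at least $D/D_{R'}$, and we are done again.
\end{proof}

\begin{claim}\label{smooth}
If $s$ is a starting state, then the function with Fourier transform $\hat F_k^s1_{G\setminus\Lambda^s}$ is bounded in modulus by $N^{-\kappa/2}/D$.
\end{claim}

\begin{proof}
Suppose not. We build a run of truncating tests, in which $W$ is an $R$-multiplier and $\lambda$ is the convolution of the $u_{2P_l}$ with $l\in S$. Initially $R=S=\emptyset$. Let $E$ be the total information of those steps taken so far that belonged to the then current $I_R$. We maintain the inequality
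\begin{equation}\label{invariant}
\|v^s\|_p\geq2^{E/2}N^{-\kappa/2-O(\gamma)}/D
\end{equation}
for the current state $s$, with an absolute implied constant. We stop as soon as $R$ is large or $E\geq\eps L/2$.

Until we stop, $s$ and all the $s_\beta$ are $R$-rich. In particular the time is not $0$, since $R$ is small and $F^s\neq0$. By \eqref{rec}, the Fourier transform of $g^s-\sum_\beta\Pr(\beta)g^{s_\beta}(\cdot-\xi_\beta a_j)$ is bounded by $2N^{-\kappa}W$, and it vanishes outside the union of $\Lambda^s$ and the $\Lambda^{s_\beta}$. So by Claim \ref{few} this function is bounded by $2N^{2\alpha-\kappa}/D$. In view of \eqref{invariant},
$$
\Big\|\sum_\xi v_\xi(\cdot-\xi a_j)\Big\|_p\geq(1-N^{-\kappa/4})\|v^s\|_p\;.
$$
If $j\notin I_R$, or if the step is unlucky, we take the branch with the largest $\|v^{s_\beta}\|_p$. Otherwise put $P=P_j$, $Q=\supp\lambda$ and $M=\max\|v_\xi\|_p\geq\|v^s\|_p/4$. One of the following cases holds.

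\smallskip
\noindent\textbf{Case 1:} Assume \eqref{orth} holds. Expanding the square pointwise shows that the left side of the last display is at most $(1+\delta)(\sum_\xi\|v_\xi\|_p^2)^{1/2}$. Also $\sum_\xi\|v_\xi\|_p^2\leq\max_\beta\Pr(\xi_\beta)\|v^{s_\beta}\|_p^2$. So some branch multiplies the norm by at least $2^{\iota/2-O(\delta)}$.

\smallskip
\noindent\textbf{Case 2:} Assume \eqref{corr} holds, say at $\xi$ and $y$, and $|Q+2P|>N^{\gamma^2}|Q|$. Then $\E_{z\in2P}|v_\xi(y+z)|^2\geq N^{-8\delta}M^2$. This average is the new value of $|v_\xi(y)|^2$ when $j$ is added to $S$. We add $j$ to $S$, and on some branch we lose a factor of only $N^{O(\delta)}$. Since $Q$ grows by a factor of $N^{\gamma^2}$, we always have $|S|\leq\gamma^{-2}$.

\smallskip
\noindent\textbf{Case 3:} Assume \eqref{corr} holds at $\xi$ and $y$, and $|Q+2P|\leq N^{\gamma^2}|Q|$. Write $v_\xi(z)=g(z+\cdot)$. By Cauchy--Schwarz there are unimodular numbers $\phi(z)$ such that $h(u)=\sum_{z\in2P}\phi(z)g(u+z)$ satisfies $\sum_u\lambda(u)|h(y+u)|^2\geq N^{-6\delta}|P|^2M^2$. By Claim \ref{flat} we have $\lambda\leq N^{\gamma^3}/|Q|$. Moreover, $Q$ is covered by $N^{\gamma^2}|Q|/|P|$ translates of $2P$. So for some $y'$,
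$$
\sum_{u\in y'+2P}|h(u)|^2\geq N^{-\gamma^2-2\gamma^3}|P|^3M^2\;.
$$
The left side does not change if $g$ is multiplied by $1_{y'+6P}*w_j$, which equals $1$ on $y'+4P$. The Fourier coefficients of this product are at most $|6P|A$ in modulus, where $A=\max_{\theta}\|g*(w_j\,e(-\theta\,\cdot))\|_\infty$. By Parseval's identity the left side is at most $|6P|^3A^2$, and so $A\geq N^{-\gamma^2}M$. Let $\theta_j$ attain the maximum. We add $j$ to $R$, multiply $W$ by $\hat w_j(\cdot-\theta_j)$, and reset $S$ to $\emptyset$. On some branch we lose a factor of at most $4N^{\gamma^2}$.

\smallskip
Case 3 occurs at most $2/\gamma$ times, so Cases 2 and 3 together occur at most $4\gamma^{-3}$ times. Hence (A) applies, and since $\delta=\gamma^5$, the inequality \eqref{invariant} is maintained. Now consider the final state, which is $R$-rich, and recall that $\|v^s\|_p\leq N^{1/p}\|g^s\|_\infty$. If $R$ is large, then $\|g^s\|_\infty\leq N^{-\kappa}/D_R\leq N^{\alpha-\kappa}/D$. If $E\geq\eps L/2$, then Claims \ref{few} and \ref{spread} give $\|g^s\|_\infty\leq2N^{2\alpha}/D$. In both cases we contradict \eqref{invariant}.
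\end{proof}

It remains to show that the large Fourier coefficients cannot cancel at $0$. We do this with a harmonic measure estimate, of the kind used by Borwein and Erd\'elyi \cite{BE} for polynomials with bounded coefficients.

\begin{proof}[End of the proof of Lemma \ref{key}]
Let $\Lambda=\Lambda(\emptyset)\cup\Spec_{N^{-\alpha}}(w)$. This set depends on neither $\zeta$ nor $x$. By Claim \ref{few} and Parseval's identity, $|\Lambda|\leq2N^{1+2\alpha}/D$. For real $|\zeta|\leq3/8$ define
$$
\Phi(\zeta)=\frac DN\sum_{\theta\in\Lambda}\E\,e\Big(\theta\sum_j\xi_ja_j\Big)\;,
$$
where the expectation is over $x$ and all paths, valid or not. Let $\sigma_j(b)$ denote the factor $\sigma_{q_j(y)}(b_j)$ used at step $j$. It depends only on $x$ and $b$. Multiplying \eqref{coupling} over all steps and expanding gives
$$
\Phi(\zeta)=\frac DN\sum_{\theta\in\Lambda}\ \sum_{S\subseteq[k]}\zeta^{|S|}\ \E_x\bigg|\E\Big[e\Big(\theta\sum_jb_ja_j\Big)\prod_{j\in S}\sigma_j(b)\ \Big|\ x\Big]\bigg|^2\;.
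$$
Thus $\Phi$ is a polynomial of degree at most $k$ with nonnegative coefficients. In particular, for all complex $|\zeta|\leq3/8$,
\begin{equation}\label{disc}
|\Phi(\zeta)|\leq\Phi(3/8)\leq2N^{2\alpha}\;.
\end{equation}

Next we bound $\Phi(0)$ from below. Let $\nu$ be the law of $\sum_jb_j(a_j-\bar a_j)$. Then $\sum_jb_ja_j-x$ has law $\nu*w$, so by Jensen's inequality and Parseval's identity,
$$
\Phi(0)\geq\frac DN\sum_{\theta\in\Lambda}|\hat\nu(\theta)|^2|\hat w(\theta)|^4\geq D\|\nu*w*w\|_2^2-N^{-2\alpha}\;.
$$
Adding $b_j(a_j-\bar a_j)$ to a sample of $w$ raises its entropy by at most $d_w(a_j-\bar a_j)\leq\gamma$. By \eqref{KV} and the flatness of $w$, we get $H(\nu*w*w)\leq\log D+2\gamma L$. Every probability measure $\mu$ has $\|\mu\|_2^2\geq2^{-H(\mu)}$, and therefore
\begin{equation}\label{centre}
\Phi(0)\geq N^{-2\gamma}-N^{-2\alpha}\geq N^{-\alpha}\;.
\end{equation}

Finally we use the fact that $a$ is dissociated. Let $\zeta$ be a Chebyshev node and let $s$ be a starting state. Only paths with $\xi=0$ contribute to $F_k^s(0)$. We have $\E\big[1_{\xi=0}2^{\sum\iota_j}\big]\leq1$, so \eqref{total} with $R=\emptyset$ gives $F_k^s(0)\leq N^{-\eps}/D$. By Claim \ref{few} we have $\Lambda^s\subseteq\Lambda$, so Claim \ref{smooth} yields
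$$
\frac DN\Big|\sum_{\theta\in\Lambda}\hat F_k^s(\theta)\Big|\leq N^{-\eps}+N^{-\kappa/2}+2N^{2\alpha-\kappa}\;.
$$
We average over $x$. By Claim \ref{valid}, the invalid paths contribute at most $2N^{2\alpha-\kappa}$ to $\Phi(\zeta)$. Hence $\Phi=O(N^{-\kappa/2})$ at all $k+1$ nodes. Interpolation at these nodes loses a factor of $O(k+1)$, so $|\Phi|\leq N^{-\kappa/3}$ on $J$.

Let $\omega>0$ be the harmonic measure of $J$, seen from $0$, in the domain $\{|\zeta|<3/8\}\setminus J$. It depends only on $\eps$. Since $\log|\Phi|$ is subharmonic, \eqref{disc} gives $\Phi(0)\leq2N^{2\alpha-\omega\kappa/3}$. Provided $\alpha<\omega\kappa/10$, this contradicts \eqref{centre}.
\end{proof}

\end{document}
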